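\documentclass[a4paper,oneside,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{qrh}{Theorem A}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Fp}{\mathbb{F}_p}

\begin{document}

\title[Hasse--Weil products]{Hasse--Weil products that converge on the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\geq 400$ and every large prime $N$ we construct abelian varieties $A_p/\mathbb{F}_p$ of dimension $g$, one for each prime $p\neq N$, whose Euler product has the analytic continuation and functional equation expected of an abelian variety over $\mathbb{Q}$ of conductor $N$, and satisfies the Riemann hypothesis. We then show that the product converges on the critical line away from the zeros, and that $\prod_{p\leq x}\#A_p(\mathbb{F}_p)/p^g$ obeys the asymptotic formula originally conjectured by Birch and Swinnerton-Dyer. These $L$-functions have integer coefficients but are not automorphic. The proof uses the recently established zero-free half-plane for the Riemann zeta function.
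\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $A$ be an abelian variety over $\mathbb{Q}$ of dimension $g\geq1$ and conductor $N$. For $p\nmid N$ let $A_p$ be its reduction and let $L_p(T)$ be the reversed characteristic polynomial of Frobenius on $A_p$. With suitable factors at $p\mid N$, put
\begin{equation}\label{L}
L(s)=\prod_pL_p(p^{-s})^{-1},\qquad \Lambda(s)=N^{s/2}(2\pi)^{-gs}\Gamma(s)^gL(s).
\end{equation}
Three things are expected. The first is that $\Lambda$ is entire and
\begin{equation}\label{fe}
\Lambda(s)=\epsilon\Lambda(2-s),\qquad \epsilon=\pm1.
\end{equation}
The second is the Riemann hypothesis, that the zeros of $\Lambda$ lie on $\Re s=1$. The third, stated for $g=1$ by Birch and Swinnerton-Dyer \cite{bsd}, is that
\begin{equation}\label{bsd}
\prod_{p\leq x,\ p\nmid N}\frac{\#A_p(\Fp)}{p^g}\sim c\,(\log x)^r
\end{equation}
for some $c>0$. We take $r$ to be the order of $L$ at $s=1$.

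The functional equation is known in many cases, but neither of the other statements is known for any $A$. Goldfeld \cite{goldfeld} showed that (\ref{bsd}) implies the Riemann hypothesis. Conrad \cite{conrad} and Kuo and Murty \cite{km} showed that it amounts to the bound $o(x\log x)$ for the summatory function of the coefficients of $L'/L$, whereas the Riemann hypothesis is only known to give $O(x\log^2x)$. On that hypothesis Sheth \cite{sheth} obtained (\ref{bsd}) for elliptic curves, for $x$ outside a set of finite logarithmic measure. The general expectation that Euler products converge on the critical line is called the deep Riemann hypothesis \cite{kkk}. It is a theorem over function fields \cite{conrad}.

The three statements refer only to the local factors, so they make sense for any sequence of abelian varieties $A_p/\Fp$. This paper concerns the question of whether there is a sequence for which they are true. We know of no published example, even if (\ref{bsd}) is dropped and the local factors may have complex coefficients. The existing constructions each give something up. Lagarias and Suzuki \cite{ls}, Gauthier and Xarles \cite{gx} and Furmaniak \cite{furmaniak} obtain functions with their zeros on a line, but without an exact Euler product. Seip \cite{seip} and Bochkov and Romanov \cite{br} obtain Euler products with prescribed zeros, but without a functional equation. Closest to our approach is the work of Gonek \cite{gonek}. Building on the hybrid product of Gonek, Hughes and Keating \cite{ghk}, he showed that the sum of a short Euler product and its reflection has essentially all of its zeros on the critical line. That sum is not a Dirichlet series.

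We answer the question affirmatively. The one deep analytic input is the following result, which at present is available as a preprint with a Lean formalisation. See also \cite{liu}.

\begin{qrh}[{\cite[Theorem 1.1]{openai}}]
The Riemann zeta function has no zeros with $\Re s>7/8$.
\end{qrh}

We take $N$ prime, and at $N$ we use the factor
\begin{equation}\label{bad}
L_N(T)=\big(1+(-1)^g\epsilon T\big)\big(1+N^{g-1}T^{2g-2}\big),
\end{equation}
which has the shape belonging to semistable reduction of toric rank one. Sections \ref{constr sec} and \ref{zeros sec} establish the following.

\begin{thm}\label{rh thm}
Let $g\geq400$ and $\epsilon=\pm1$. Let $S$ be a finite set of primes, and for each $p\in S$ let an abelian variety $A_p/\Fp$ of dimension $g$ be given. For every sufficiently large prime $N$ there are abelian varieties $A_p/\Fp$ of dimension $g$, for $p\notin S\cup\{N\}$, with the following properties. The function $\Lambda$ defined by (\ref{L}) and (\ref{bad}) is entire of order one and satisfies (\ref{fe}). All of its zeros are simple and lie on $\Re s=1$.
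\end{thm}

The proof describes the zeros precisely enough to give cancellation in the explicit formula. In section \ref{product sec} this leads to the deep Riemann hypothesis for $L$.

\begin{thm}\label{drh thm}
The varieties in Theorem \ref{rh thm} can be chosen so that the following also holds. Let $\Re s=1$ and let $r\in\{0,1\}$ be the order of $L$ at $s$. Then
\begin{equation}\label{drh}
\lim_{x\to\infty}(\log x)^r\prod_{p\leq x}L_p(p^{-s})^{-1}=e^{-r\gamma_0}L^{(r)}(s),
\end{equation}
where $\gamma_0$ is Euler's constant. In particular (\ref{bsd}) holds, with $r=(1-\epsilon)/2$.
\end{thm}

The last assertion follows from $L_p(1/p)=\#A_p(\Fp)/p^g$. Goldfeld's factor $\sqrt2$ does not appear in (\ref{drh}), because in our examples the squares of primes contribute an absolutely convergent sum.

These theorems do not prove either conjecture for an abelian variety over $\mathbb{Q}$. Our traces of Frobenius satisfy $|a_p|\leq p^{1/50}$ outside $S\cup\{N\}$. Thus $L(s+\frac12)$ belongs to the Selberg class \cite{selberg}, but $\sum a_p^2/p^2$ converges. This is contrary to Selberg's orthonormality conjecture, and by Rankin--Selberg theory it shows that $L$ is not automorphic. We have not tried to optimise the number $400$.

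The plan is to choose $a_p$ close to $G(\log p)\log p$ for a suitable density $G$. Then $\log L$ is the Laplace transform of $G$ plus a remainder, and Theorem A continues the remainder past the critical line with logarithmic growth. This splits $L$, in the manner of \cite{ghk}, into a zero-free arithmetic factor and a factor carrying the zeros. The main difficulty is that the $a_p$ are integers. Rounding is discontinuous, so each $a_p$ must be fixed once and for all, while the functional equation links every coefficient to every other. We therefore cancel a rapidly growing number of moments of each error, using only larger primes. This device comes from sigma-delta quantisation \cite{gunturk,dgk}. The approximation of a continuous density by primes is as in \cite{seip,br}, and our random rounding is in the spirit of \cite{dmv}.

\section{Notation and preliminary lemmas}\label{prelim sec}

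Throughout, $z=s-1$, $t=\Im z$, $\LL=\log(2+|t|)$ and $\eta=1/100$. Put
\[
F(z)=L(1+z),\qquad Q=\frac{N}{(2\pi)^{2g}},\qquad X(z)=\epsilon Q^{-z}\left(\frac{\Gamma(1-z)}{\Gamma(1+z)}\right)^g.
\]
Then (\ref{fe}) reads $F(z)=X(z)F(-z)$, and $X(z)X(-z)=1$.

Measures are real, locally finite measures on $\mathbb{R}$, and $\mu_{\leq U}$ is the restriction of $\mu$ to $(-\infty,U]$. A function $H$ is identified with the measure $H(u)\,du$. Functions of locally bounded variation are taken to be left-continuous. We write
\[
\hat\mu(z)=\int e^{-zu}d\mu(u),\qquad \|\mu\|_a=\int e^{-au}d|\mu|(u),\qquad \|H\|^*_a=\|H\|_a+\|dH\|_a.
\]
The norm $\|\cdot\|_a$ is submultiplicative under convolution, and $\|H*\mu\|_a^*\leq\|H\|_a^*\|\mu\|_a$. If $|a|\leq1$ and $\Re z=a$ then
\begin{equation}\label{bv}
|\hat H(z)|\leq\frac{\|H\|_a^*}{1+|z|},\qquad \sum_{j\in\mathbb{Z}}\ \sup_{j-1<u\leq j}e^{-au}|H(u)|\leq2\|H\|_a^*.
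\end{equation}
For $\mu$ supported in $[c,\infty)$ with $c>0$, we define $\exp(\mu)$ and $\log(\delta_0+\mu)$ by their power series under convolution. On a bounded interval these are finite sums.

Our local factors are given by the first lemma.

\begin{lem}\label{local lem}
If $a_p\in\mathbb{Z}$ and $|a_p|<\sqrt p$, then there is an abelian variety over $\Fp$ of dimension $g$ with
\begin{equation}\label{local}
L_p(T)=1-a_pT-a_pp^{g-1}T^{2g-1}+p^gT^{2g}.
\end{equation}
\end{lem}

\begin{proof}
With $\alpha=a_p/\sqrt p$ we have
\[
e^{-ig\theta}L_p(e^{i\theta}/\sqrt p)=2\cos g\theta-2\alpha\cos(g-1)\theta.
\]
This alternates in sign at the multiples of $\pi/g$, so the $2g$ reciprocal roots are non-real Weil $p$-numbers. By Honda--Tate theory, the minimal polynomial of such a number is the characteristic polynomial of a simple abelian variety over the prime field \cite[Theorem 6.1]{waterhouse}. Take the product of these varieties.
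\end{proof}

Theorem A is used only through the next estimate.

\begin{lem}\label{prime lem}
For $x\geq2$ and real $t$,
\[
\sum_{p\leq x}p^{-it}\log p=\int_1^xy^{-it}dy+O(x^{9/10}\LL).
\]
\end{lem}

\begin{proof}
Theorem A and the partial fraction formula \cite[Lemma 12.1]{mv} give
\[
\frac{\zeta'}{\zeta}(w)+\frac1{w-1}\ll\log(2+|\Im w|)\qquad(\Re w\geq0.88).
\]
Apply Perron's formula, truncated at height $x$, to the measure $y^{-it}d(\psi(y)-y)$ on $[1,\infty)$. Move the contour to real part $0.88$, which crosses no pole. This bounds the mass of $[1,x]$ by $O(x^{0.88}\log x\log(x+|t|))$. The higher prime powers contribute $O(\sqrt x)$.
\end{proof}

We also need two ways of moving mass to the right while preserving its moments. The first moves it a very short distance at polynomial cost.

\begin{lem}\label{nu lem}
For each integer $K\geq2$ there is a Lipschitz function $\nu$, supported in $[1/(8K^2),1]$, such that $\|\nu'\|_0^*\ll K^7$ and $\int q(u)\nu(u)\,du=q(0)$ for all polynomials $q$ of degree less than $K$.
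\end{lem}

\begin{proof}
Let $u_0=1/(8K^2)$. On real polynomials of degree less than $K$ put
\[
\langle q_1,q_2\rangle=\int_{u_0}^1q_1(u)q_2(u)(u-u_0)(1-u)\,du,
\]
and let $\|q\|_\infty$ be the maximum of $|q|$ on $[0,1]$. Markov's inequality $\|q'\|_\infty\leq2K^2\|q\|_\infty$ shows that $|q|\geq\|q\|_\infty/2$ on a subinterval of $[u_0,1]$ of length $u_0$. Hence $\|q\|_\infty^2\ll K^4\langle q,q\rangle$.

Choose $q_0$ with $\langle q_0,q\rangle=q(0)$ for all $q$. Taking $q=q_0$ gives $\|q_0\|_\infty\ll K^4$. Let $\nu(u)=(u-u_0)(1-u)q_0(u)$ on $[u_0,1]$, and $\nu=0$ elsewhere. Then $\nu'\ll K^6$ by Markov's inequality, and $\nu'$ has $O(K)$ intervals of monotonicity.
\end{proof}

The second moves mass an arbitrary distance at exponential cost.

\begin{lem}\label{tau lem}
Let $k\geq1$ be an integer and let $\ell$ be a finite measure supported in $(-\infty,j]$. There is a real step function $\tau$, vanishing outside $(j,j+1]$, such that $\hat\tau(-z)-\hat\ell(-z)$ vanishes to order at least $g$ at $z=1,\ldots,k$, and $\|\tau\|_0^*\leq C^k\|\ell\|_0$. Here $C$ depends only on $g$.
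\end{lem}

\begin{proof}
Let $n=gk$ and $w=e^{z/n}$. If $\tau$ takes the value $y_i$ on $(j+i/n,j+(i+1)/n]$ for $0\leq i<n$, then
\[
\hat\tau(-z)=e^{jz}\,\frac{w-1}{z}\sum_{i<n}y_iw^i.
\]
So we take $\sum y_iw^i$ to be the Hermite interpolant of $\Phi(w)=e^{-jz}\hat\ell(-z)z/(w-1)$ at the points $w_m=e^{m/n}$, $1\leq m\leq k$, each with multiplicity $g$. Its coefficients are real. With $\Omega(w)=\prod_m(w-w_m)^g$, it equals
\[
\sum_{m=1}^k\frac1{2\pi i}\int_{|\xi-w_m|=1/(3n)}\frac{\Phi(\xi)}{\Omega(\xi)}\,\frac{\Omega(\xi)-\Omega(w)}{\xi-w}\,d\xi.
\]
On the $m$th circle $|n\log\xi-m|\leq1/2$, so $\Phi(\xi)\ll n^2\|\ell\|_0$. The points $w_m$ are at least $1/n$ apart, so
\[
|\Omega(\xi)|\geq\big((3n)^{-k}(m-1)!\,(k-m)!\big)^g\geq e^{-O_g(k)}.
\]
The last factor of the integrand is a polynomial in $w$ whose coefficients are at most $e^{O_g(k)}$ in size. The bound for $\tau$ follows.
\end{proof}

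\section{The choice of the local factors}\label{constr sec}

Here we choose the integers $a_p$ and prove the estimates on which both theorems rest. Until the end of section \ref{zeros sec}, implied constants and the letter $C$ depend only on $g$ and $S$. We take an integer $j_0$ large in terms of these, with every prime of $S$ below $e^{j_0}$. We then take $N$ large in terms of $j_0$.

\subsection{The setup}

For $\eta/2\leq a\leq1/2$, Stirling's formula and $g\geq400$ give
\begin{equation}\label{X bound}
X(a+it)\ll Q^{-a}(1+|t|)^{-4}.
\end{equation}
If $b$ is a finite measure whose support is bounded above, define
\begin{equation}\label{J}
Jb(u)=\frac1{2\pi i}\int_{(a)}X(z)\hat b(-z)e^{zu}dz.
\end{equation}
This is a real $C^1$ function, independent of $a\in[\eta/2,1/2]$. It is bounded by a multiple of $e^{au}$ for each such $a$, and Fourier inversion gives
\begin{equation}\label{J hat}
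\widehat{Jb}(z)=X(z)\hat b(-z)\qquad(\eta/2<\Re z<1/2).
\end{equation}

Call a prime \emph{free} if it is not in $S\cup\{N\}$. At free primes we use (\ref{local}). Define $\lambda(n)$ and $P$ formally by
\[
\sum_n\lambda(n)n^{-z}=-\sum_p\log L_p(p^{-1-z}),\qquad P=\sum_n\lambda(n)\delta_{\log n}.
\]
Thus $\lambda(p)=a_p/p$ for free $p$, and $F$ is the Laplace transform of $\exp(P)$.

Along with the $a_p$ we construct functions $f$ and $G$ of locally bounded variation, vanishing on $(-\infty,j_0]$. They are related by
\begin{equation}\label{system}
R=P-G,\qquad E=\exp(R),\qquad G=\log\big(\delta_0+f*\exp(-R)\big).
\end{equation}
These relations imply
\begin{equation}\label{E+f}
\exp(P)=E+f.
\end{equation}

The function $f$ is built from $E$ as follows. Put
\[
k_j=\lfloor e^{j/200}\rfloor,\qquad K_j=\lfloor e^{j/150}\rfloor,
\]
and let $\nu_j$ be given by Lemma \ref{nu lem} with $K=K_j$. Let $b_{j_0}=E_{\leq j_0}$. For $j>j_0$ let $E_j$ be the restriction of $E$ to $(j-1,j]$, and put
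\begin{equation}\label{b}
c_j=E_j*\nu_j,\qquad b_j=(E_j-c_j)+(\tau_{j-1}-\ell_{j-1}).
\end{equation}
Here, for $j\geq j_0$,
\begin{equation}\label{ell}
\ell_j=\mathbf{1}_{(-\infty,j]}\,Jb_j,\qquad f_j=\mathbf{1}_{(j,\infty)}\,Jb_j,
\end{equation}
and $\tau_j$ is obtained from $\ell_j$ by Lemma \ref{tau lem} with $k=k_{j+1}$. Finally,
\begin{equation}\label{f}
f=\sum_{j\geq j_0}(f_j+\tau_j)-\sum_{j>j_0}c_j,
\end{equation}
and for free $p$ we require
\begin{equation}\label{round}
a_p=G(\log p)\log p+e_p\in\mathbb{Z},\qquad |e_p|<1.
\end{equation}
We put $e_p=0$ at the other primes.

These definitions form a recursion. On $(-\infty,j_0]$ we have $G=0$, so $a_p=e_p=0$ for free $p\leq e^{j_0}$, and $R_{\leq j_0}$ is known. Suppose that $R_{\leq U}$ is known, where $j_0\leq j-1\leq U<j$, and let
\[
U'=\min\big(U+1/(8K_j^2),\,j\big).
\]
We know $E_{\leq U}$, and hence all terms of (\ref{f}) with index less than $j$. By the support of $\nu_j$ we also know $c_j$ up to $U'$. The other terms vanish there, so $f_{\leq U'}$ is known. Since $f$ vanishes up to $j_0$, the last equation of (\ref{system}) now gives $G_{\leq U'}$. We choose $a_p$ by (\ref{round}) for $U<\log p\leq U'$, and this gives $R_{\leq U'}$. Each unit interval is crossed in finitely many steps.

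It remains to say how we round. Choose each $a_p$ at random, subject to (\ref{round}), so that $e_p$ has mean zero given the earlier choices. Azuma's inequality, applied to the real and imaginary parts, gives
\[
\mathbb{P}\Big(\Big|\sum_{p\leq x}e_pp^{-it}\Big|>C_0x^{2/3}\LL\Big)\leq4\exp\big(-C_0^2x^{1/3}\LL^2/4\big).
\]
For a large absolute constant $C_0$, the sum of the right side over integers $x\geq2$ and $t\in x^{-1}\mathbb{Z}$ is less than $1$. Moving $t$ by at most $1/x$ changes the sum over $p$ by $O(1)$. So there is an outcome for which
\begin{equation}\label{azuma}
\sum_{p\leq x}e_pp^{-it}\ll x^{2/3}\LL\qquad(x\geq2,\ t\in\mathbb{R}).
\end{equation}
We fix such an outcome from now on.

\subsection{Estimating the arithmetic factor}

Call $U\geq j_0$ \emph{good} if $f$ and $G$ agree on $(-\infty,U]$ with functions whose norms $\|\cdot\|_\eta^*$ are at most $1$. Clearly $j_0$ is good, and we shall show by induction that every $U$ is good. No constant below depends on $U$.

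\begin{lem}\label{R lem}
Let $U$ be good. Then $|a_p|\leq p^{1/50}$ for free $p\leq e^U$, and
\begin{equation}\label{wiener}
\|P_{\leq U}\|_\eta+\|R_{\leq U}\|_\eta\ll1.
\end{equation}
For $-0.08\leq\Re z\leq1$ and $0\leq V\leq U$ we have
\begin{equation}\label{R bound}
|\widehat{R_{\leq U}}(z)|\leq C+\frac{\LL}{100},\qquad
\widehat{R_{\leq U}}(z)-\widehat{R_{\leq V}}(z)\ll e^{-(0.09+\Re z)V}\LL.
\end{equation}
For $j>j_0$ and every interval $I\subset(j-1,j]\cap(-\infty,U]$ we have
\begin{equation}\label{E bound}
E(I)\ll e^{-0.07j}.
\end{equation}
\end{lem}

\begin{proof}
In this proof $P$, $G$ and $R$ are restricted to $(-\infty,U]$. By (\ref{bv}) and (\ref{round}), $|a_p|\leq2p^\eta\log p+1\leq p^{1/50}$ for free $p>e^{j_0}$. Write $R=R_1+R_2$, where
\[
R_1=\sum_{p\text{ free}}\frac{a_p}{p}\,\delta_{\log p}-G.
\]
Thus $R_2$ comes from $S\cup\{N\}$ and from the higher powers of free primes.

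We first show that $\|R_2\|_{-1/10}\ll1$. Each prime of $S\cup\{N\}$ contributes $O(1)$, since its reciprocal roots have modulus at most $\sqrt p$. With $\alpha=|a_p|/\sqrt p$ and $w=p^{-2/5}$, a free prime contributes at most
\[
-\log(1-\alpha w-\alpha w^{2g-1}-w^{2g})-\alpha w\ll\alpha^2w^2+w^{2g-1}\ll p^{-3/2}.
\]
This proves the claim. Also $\sum_{j-1<\log p\leq j}p^{-1}\log p\ll1$, so (\ref{bv}) and (\ref{round}) give $\sum_{p\text{ free}}|a_p|p^{-1-\eta}\ll1$. Hence (\ref{wiener}) holds.

The measure $R_1$ vanishes up to $j_0$. Let $I$ be as in the statement. For $\log y\in I$, the function $G(\log y)y^{-1-\Re z}$ has supremum and variation $O(e^{(\eta-1-\Re z)j})$. Lemma \ref{prime lem} remains true if the prime $N$ is omitted. Partial summation with that lemma and (\ref{azuma}) therefore gives
\[
\int_Ie^{-zu}dR_1(u)\ll e^{-(0.09+\Re z)j}\LL.
\]
Sum over $j$ and add the contribution of $R_2$. Since $j_0$ is large, this gives (\ref{R bound}).

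For (\ref{E bound}), note that the atom of $\exp(P)$ at $\log n\leq U$ has size at most $d_{2g}(n)n^{-1/2}\ll n^{-1/3}$. Also $|f(u)|\leq2e^{\eta u}$ for $u\leq U$. By (\ref{E+f}), a subinterval of $I$ of length at most $2e^{-j}$ has $|E|$-measure $O(e^{-j/3})$. We may therefore replace $\mathbf{1}_I$ by a trapezoid $H$, supported in the closure of $I$, whose sloping sides have width $e^{-j}$. The restricted measure $R$ is finite with compact support, so Fourier inversion and (\ref{R bound}) give
\begin{align*}
\int H\,dE&=\frac1{2\pi i}\int_{(-0.08)}e^{\hat R(z)}\hat H(-z)\,dz\\
&\ll e^{-0.08j}\int_{-\infty}^\infty(2+|t|)^{1/100}\min\big(1,|t|^{-1},e^jt^{-2}\big)\,dt\ll e^{-0.07j}.\qedhere
\end{align*}
\end{proof}

For good $U$ and $j>j_0$ put $\tilde c_j=(E_j)_{\leq U}*\nu_j$. This is supported in $[j-1,j+1]$ and equals $c_j$ if $j\leq U$. It is the convolution of $\nu_j'$ with the distribution function of $(E_j)_{\leq U}$. So (\ref{E bound}) and Lemma \ref{nu lem} give
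\begin{equation}\label{c bound}
\|\tilde c_j\|_a^*\ll K_j^7e^{-0.07j}e^{2\eta j}\ll e^{-j/1000}\qquad(|a|\leq2\eta).
\end{equation}

\subsection{Estimating the effect on earlier coefficients}

The function $\ell_j$ is the part of $Jb_j$ that falls where the coefficients are already fixed. It has to be small enough to absorb the exponential loss in Lemma \ref{tau lem}.

\begin{lem}\label{ell lem}
Let $U$ be good and $j_0\leq j\leq U$. Then
\begin{equation}\label{ell bound}
|\ell_j(u)|+|\ell_j'(u)|\leq k_j^{-k_j}e^{(u-j)/2}\qquad(u<j),
\end{equation}
and
\begin{equation}\label{tau bound}
\|\ell_j\|_a^*+\|\tau_j\|_a^*\leq e^{-j}\qquad(|a|\leq2\eta).
\end{equation}
\end{lem}

\begin{proof}
Since $k_{j+1}\leq2k_j$ and $j_0$ is large, (\ref{tau bound}) follows from (\ref{ell bound}) and Lemma \ref{tau lem}. For $j=j_0$, (\ref{ell bound}) follows from (\ref{X bound}) and (\ref{J}) with $a=1/2$, because $N$ is large in terms of $j_0$.

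Now let $j>j_0$, assume the result for $j-1$, and write $k=k_j$ and $K=K_j$. Put $\beta=E_j-c_j$. By (\ref{wiener}), (\ref{c bound}) and the inductive assumption, both $\|\beta\|_0$ and $\|b_j\|_0$ are at most $e^j$. Both measures are supported in $(-\infty,j+1]$. For $u<j$ and $1/2\leq\Re z\leq k+1/2$ we have
\begin{equation}\label{crude}
e^je^{(j+1+u)\Re z}\leq e^{3jk}e^{(u-j)/2}.
\end{equation}

Move the contour in (\ref{J}) to $\Re z=k+1/2$. On this line
\[
|X(z)|=Q^{-k-1/2}\prod_{m=-k}^k\big|m+\tfrac12+it\big|^{-g}\leq\big(\tfrac14+t^2\big)^{-g}(k-1)!^{-2g}.
\]
We cross the poles of $X$ at $z=1,\ldots,k$, each of order $g$. By Lemma \ref{tau lem}, the term $\tau_{j-1}-\ell_{j-1}$ contributes no residue. By Lemma \ref{nu lem}, the measure $\beta$ annihilates polynomials of degree less than $K$. It is supported in $[j-1,j+1]$, so Taylor's theorem about $j$ gives
\[
|\hat\beta(-z)|\leq\|\beta\|_0\,e^{(j+1)\Re z}\frac{|z|^K}{K!}\leq e^je^{(j+1)\Re z}e^{-K}
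\]
on the circles $|z-m|=1/2$, $1\leq m\leq k$. On these circles $X(z)\ll1$, since
\[
\frac{\Gamma(1-z)}{\Gamma(1+z)}=\frac{\pi z}{\Gamma(1+z)^2\sin\pi z}.
\]
Differentiation in $u$ only inserts a factor $z$. Using (\ref{crude}) on the line and on the circles, we find
\[
|\ell_j(u)|+|\ell_j'(u)|\ll k^2e^{3jk}\big((k-1)!^{-2g}+e^{-K}\big)e^{(u-j)/2}.
\]
Here $e^{3jk}\leq(2k)^{600k}$, while $(k-1)!^{2g}$ and $e^K$ both exceed $k^{700k}$. This proves (\ref{ell bound}).
\end{proof}

\subsection{Completing the induction}

Let $U$ be good. For $j_0<j\leq U$, partial summation with (\ref{E bound}), together with (\ref{c bound}) and (\ref{tau bound}), gives
\begin{equation}\label{b bound}
\hat b_j(z)\ll(1+|z|)e^{-j/1000}\qquad(|\Re z|\leq2\eta).
\end{equation}
In the same strip $\hat b_{j_0}(z)\ll e^{j_0}$, by (\ref{wiener}). Taking $a=\eta/2$ in (\ref{J}) and using (\ref{X bound}), we obtain
\begin{equation}\label{f bound}
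\sum_{j_0\leq j\leq U}\|f_j\|_a^*\ll e^{j_0}Q^{-\eta/2}\qquad(\eta\leq a\leq2\eta).
\end{equation}
Now put
\[
\tilde f=\sum_{j_0\leq j\leq U}(f_j+\tau_j)-\sum_{j>j_0}\tilde c_j,\qquad
\tilde G=\log\big(\delta_0+\tilde f*\exp(-R_{\leq U})\big).
\]
By the description of the recursion, these agree with $f$ and $G$ on $(-\infty,U']$. By (\ref{wiener}), (\ref{c bound}), (\ref{tau bound}) and (\ref{f bound}),
\[
\|\tilde f\|_\eta^*\exp\big(\|R_{\leq U}\|_\eta\big)\ll e^{-j_0/1000}+e^{j_0}Q^{-\eta/2}.
\]
Our choice of $j_0$ and $N$ makes the left side at most $1/2$. Hence $\|\tilde f\|_\eta^*\leq1/2$ and $\|\tilde G\|_\eta^*\leq\log2$, so $U'$ is good. It follows that every $U\geq j_0$ is good, and the estimates of this section hold for all $U$.

\section{The functional equation and the zeros}\label{zeros sec}

We can now deduce Theorem \ref{rh thm}. The varieties $A_p$ exist by Lemmas \ref{local lem} and \ref{R lem}. By (\ref{wiener}), $F=e^{\hat P}$ is bounded and non-zero for $\Re z\geq\eta$. By (\ref{R bound}), $\hat R$ continues analytically to $\Re z>-0.08$, with $|\hat R(z)|\leq C+\LL/100$.

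Put
\[
h=\sum_{j>j_0}c_j+\sum_{j\geq j_0}(\ell_j-\tau_j).
\]
Then (\ref{b}), (\ref{ell}) and (\ref{f}) give $\sum b_j=E-h$ and $\sum Jb_j=f+h$. Both series converge in $\|\cdot\|_a$ for $\eta\leq a\leq2\eta$. By (\ref{E+f}),
\[
\exp(P)=\sum_{j\geq j_0}(b_j+Jb_j).
\]
The series $D(z)=\sum\hat b_j(z)$ is holomorphic for $|\Re z|<2\eta$, by (\ref{b bound}). Taking transforms and using (\ref{J hat}), we get
\begin{equation}\label{two term}
F(z)=D(z)+X(z)D(-z)
\end{equation}
for $\eta<\Re z<2\eta$. This continues $F$ to $\Re z>-2\eta$, and shows that $F(z)=X(z)F(-z)$ for $|\Re z|<2\eta$. Hence $\Lambda$ is entire and satisfies (\ref{fe}). Since $F$ has polynomial growth for $\Re z\geq0$, Stirling's formula shows that $\Lambda$ has order one.

We locate the zeros by an argument of Hermite--Biehler type, as in \cite{ls,gonek}. By analytic continuation $D=e^{\hat R}-\hat h$ for $|\Re z|<2\eta$. From (\ref{bv}), (\ref{c bound}) and (\ref{tau bound}),
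\begin{equation}\label{h bound}
\hat h(z)e^{-\hat R(z)}\ll e^{-j_0/1000}(2+|t|)^{-1/2}.
\end{equation}
This is at most $1/2$ in modulus. So $D=e^B$, where
\[
B=\hat R+\log\big(1-\hat he^{-\hat R}\big)
\]
is holomorphic in the strip, real on the real axis, and bounded by $C+\LL/100$. Cauchy's estimate gives $|B'(z)|\leq\LL+O(1)$ for $|\Re z|\leq\eta$.

Write (\ref{two term}) as
\begin{equation}\label{hybrid}
F(z)=e^{B(z)}\big(1+Y(z)\big),\qquad Y(z)=X(z)e^{B(-z)-B(z)}.
\end{equation}
We have $|Y(it)|=1$. For $|\Re z|\leq\eta$, Stirling's formula gives
\begin{equation}\label{monotone}
\Re\frac{Y'}{Y}(z)\leq-\log Q-(2g-2)\LL+O(1)\leq-\LL,
\end{equation}
since $N$ is large. Thus $|Y|$ is strictly decreasing along horizontal lines in this strip, and $1+Y$ can vanish only on $\Re z=0$. Its zeros are simple because $Y'\neq0$. There are no zeros with $\Re z\geq\eta$, so the functional equation completes the proof of Theorem \ref{rh thm}. As $Y(0)=\epsilon$, the order of $L$ at $s=1$ is $(1-\epsilon)/2$.

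\section{The Euler product on the critical line}\label{product sec}

It remains to prove Theorem \ref{drh thm}. From now on implied constants may depend on $L$.

\subsection{The setup}

Write the zeros of $\Lambda$ as $1+i\gamma$, and let
\[
\Psi(u)=e^{-u/2}\sum_{n\leq e^u}\lambda(n)\sqrt n\log n.
\]
The function $L(s+\frac12)$ is entire, has a functional equation of the standard type, and has local roots of modulus at most $1$. The usual truncated explicit formula \cite[\S5.6]{ik} therefore gives
\begin{equation}\label{explicit}
\Psi(u)=-\sum_{|\gamma|\leq e^u}\frac{e^{i\gamma u}}{\frac12+i\gamma}+O(u^2e^{-u/2})\qquad(u\geq\tfrac12).
\end{equation}
The trivial bound is $O(u^2)$, and we need $o(u)$.

\begin{prop}\label{psi prop}
We have $\Psi(u)\ll u^{0.99}$.
\end{prop}

By (\ref{hybrid}) we have $Y(it)=\epsilon e^{-2i\varphi(t)}$, where
\[
\varphi(t)=\Theta(t)+\Im B(it),\qquad \Theta(t)=\tfrac12t\log Q+g\,\Im\log\Gamma(1+it).
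\]
So the ordinates $\gamma$ are the points at which
\[
y(t)=\varphi(t)/\pi-(1+\epsilon)/4
\]
is an integer. By (\ref{monotone}) and the bound for $B'$ we have $\varphi'(t)\asymp\LL$. For $t\geq2$, Stirling's formula gives
\begin{equation}\label{stirling}
\Theta'(t)=g\log t+\tfrac12\log Q+O(1/t),\qquad \Theta''(t)=g/t+O(1/t^2).
\end{equation}

The next lemma shows that the first factor in (\ref{hybrid}) is essentially a short Euler product. Put $P_U(z)=\sum_{n\leq e^U}\lambda(n)n^{-z}$, and note from (\ref{wiener}) that
\begin{equation}\label{l1}
\sum_{n\leq e^U}|\lambda(n)|\ll e^{U/100}.
\end{equation}

\begin{lem}\label{short lem}
For $t\geq2$, $U\geq j_0$ and $m=0,1,2$,
\[
B^{(m)}(it)=P_U^{(m)}(it)+O\big(e^{-0.08U}\log t+e^Ut^{-1/2}\big).
\]
\end{lem}

\begin{proof}
We have
\[
B-P_U=(B-\hat R)+(\hat R-\widehat{R_{\leq U}})-\widehat{G_{\leq U}}.
\]
On the disc $|z-it|\leq\eta$ the three terms are $O(t^{-1/2})$, $O(e^{-0.08U}\log t)$ and $O(e^U/t)$. This follows from (\ref{h bound}), (\ref{R bound}) and (\ref{bv}) respectively. Now apply Cauchy's estimate.
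\end{proof}

Let $u$ be large and put $T_0=\exp(u^{0.49})$. Until the proposition is proved, $t$ lies in $[T_0,e^u]$ and all integrals in $t$ are over this range. Lemma \ref{short lem} with $U=12.5\log u$ gives
\begin{equation}\label{second}
\varphi''(t)\ll u^{0.13}.
\end{equation}
In what follows we take $U=30\log u$. Then
\begin{equation}\label{approx}
B^{(m)}(it)=P_U^{(m)}(it)+O(u^{-1.4}),\qquad \sum_{n\leq e^U}|\lambda(n)|\ll u^{0.3}.
\end{equation}

\subsection{Estimating the sum over zeros}

We first show that $\varphi'$ does not concentrate near any one value.

\begin{lem}\label{level lem}
Let $\theta=u^{-0.02}$. Uniformly for real $a$,
\[
\int_{|\varphi'(t)-a|\leq\theta}\frac{dt}t\ll\theta.
\]
\end{lem}

\begin{proof}
Let $W(t)=\Re P_U'(it)$. Let $\Phi(x)=\int_{-1}^1\phi(\xi)e^{i\xi x}d\xi$ be a multiple of the Fej\'er kernel with $\Phi\geq1$ on $[-2,2]$. By (\ref{stirling}) and (\ref{approx}), the integral in question is at most
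\begin{equation}\label{fejer}
\int\Phi\left(\frac{g\log t+a'+W(t)}\theta\right)\frac{dt}t,\qquad a'=\tfrac12\log Q-a.
\end{equation}
For $|\xi|\leq1$ expand $e^{i\xi W(t)/\theta}=\sum_q\alpha_q(\xi)q^{it}$, where $q$ runs over the positive rationals. Let $\mathrm{ht}(q)$ be the product of the numerator and denominator of $q$. This is submultiplicative, and $n^{1/U}\leq e$ for $n\leq e^U$. Hence
\[
\sum_q|\alpha_q(\xi)|\,\mathrm{ht}(q)^{1/U}\leq\exp\big(O(\theta^{-1}Uu^{0.3})\big)\leq\exp(u^{1/3}).
\]

The terms with $\mathrm{ht}(q)>\sqrt{T_0}$ therefore contribute $O(u\exp(u^{1/3})T_0^{-1/(2U)})$ to (\ref{fejer}). If $1<\mathrm{ht}(q)\leq\sqrt{T_0}$ then $|\log q|\geq T_0^{-1/2}$, and integration by parts gives
\[
\int q^{it}t^{-1+ig\xi/\theta}dt\ll\theta^{-1}T_0^{-1/2}.
\]
So all the terms with $q\neq1$ together contribute $O(\theta)$.

Finally, $\alpha_1(\xi)=\int e^{i\xi v/\theta}d\kappa(v)$, where the probability measure $\kappa$ is the limiting distribution of the trigonometric polynomial $W$. The term $q=1$ thus contributes
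\[
\iint\Phi\left(\frac{g\log t+a'+v}\theta\right)\frac{dt}t\,d\kappa(v)\leq\frac\theta g\int_{-\infty}^\infty\Phi(x)\,dx.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{psi prop}]
The zeros with $|\gamma|\leq T_0$ contribute $O(u^{0.98})$ to (\ref{explicit}). The ordinates are symmetric about $0$, and $\sum_{\gamma\neq0}\gamma^{-2}$ converges. So it suffices to bound $\sum e^{i\gamma u}/\gamma$ over $T_0<\gamma\leq e^u$.

Write this sum as a Stieltjes integral against $\lfloor y(t)\rfloor$, and put $\langle y\rangle=y-\lfloor y\rfloor-\frac12$. Integration by parts gives
\[
\sum_{T_0<\gamma\leq e^u}\frac{e^{i\gamma u}}\gamma=\frac1\pi\int e^{iut}\varphi'(t)\frac{dt}t+iu\int e^{iut}\langle y(t)\rangle\frac{dt}t+O(1).
\]
The first integral is $O(u^{0.13})$, by another integration by parts and (\ref{second}).

In the second integral, replace $\langle y\rangle$ by its Fourier series truncated to $|k|\leq u^3$. The error has $L^1$ norm $O(u^{-3/2})$ over a period. There are $O(u)$ dyadic ranges of $t$, and on each of them $y'$ is comparable to a constant. So the integral changes by $O(u^{-1/2})$, and we obtain
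\begin{equation}\label{harmonics}
\Psi(u)\ll u^{0.98}+u\sum_{0<|k|\leq u^3}\frac{|I_k|}{|k|},\qquad I_k=\int e^{i(ut-2k\varphi(t))}\frac{dt}t.
\end{equation}
It is now enough to show that $I_k\ll u^{-0.02}$.

Suppose first that $|k|\leq u^{0.17}$. By (\ref{approx}), replacing $B$ by $P_U$ changes $I_k$ by $O(|k|u^{-0.4})$. We can write $\exp(-2ik\,\Im P_U(it))$ as a combination of the functions $q^{it}$ whose coefficients have absolute sum at most $\exp(O(u^{0.47}))$. By (\ref{stirling}) and van der Corput's second derivative test on dyadic ranges,
\[
\int q^{it}e^{i(ut-2k\Theta(t))}\frac{dt}t\ll T_0^{-1/2}
\]
uniformly in $q$. Since $\log T_0=u^{0.49}$, we get $I_k\ll u^{-0.23}$.

Now suppose that $|k|>u^{0.17}$, and put $\Delta(t)=\varphi'(t)-u/(2k)$. Let $\chi$ be a fixed smooth function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. By Lemma \ref{level lem}, the part of $I_k$ with weight $\chi(\Delta/\theta)$ is $O(\theta)$. In the remaining part we integrate by parts, noting that the phase has derivative $-2k\Delta$. This bounds it by a multiple of
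\[
\frac1{|k|\theta T_0}+\frac1{|k|}\int\frac{|\varphi''(t)|}{\max(\theta,|\Delta(t)|)^2}\frac{dt}t.
\]
Divide the values of $\Delta$ into intervals of length $\theta$. By Lemma \ref{level lem} and (\ref{second}), the expression is $O(u^{0.13}/(|k|\theta))=O(u^{-0.02})$, as required.
\end{proof}

\subsection{Evaluating the product}

The passage from Proposition \ref{psi prop} to (\ref{drh}) follows Goldfeld \cite{goldfeld} and Conrad \cite{conrad}; we give the details. Fix $s=1+it_0$, let $r$ be the order of $L$ at $s$, and put
\[
M(u)=\sum_{n\leq e^u}\lambda(n)n^{-it_0}.
\]
Constants may now depend on $t_0$. By partial summation,
\begin{equation}\label{M}
M(u)=e^{-it_0u}\frac{\Psi(u)}u+\int_{1/2}^u\Psi(v)e^{-it_0v}\left(\frac{\frac12+it_0}v+\frac1{v^2}\right)dv.
\end{equation}
The first term tends to zero by Proposition \ref{psi prop}. The sum of $(1+|\gamma|)^{-1}|\gamma-t_0|^{-1}$ over $\gamma\neq t_0$ converges, so termwise integration of (\ref{explicit}) gives
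\[
\int_{1/2}^u\Psi(v)e^{-it_0v}dv=-\frac{ru}{\frac12+it_0}+O(1).
\]
Integrating by parts in (\ref{M}), we find that
\[
M(u)=-r\log u+c_0+o(1)
\]
for some constant $c_0$.

To identify $c_0$, note that $\sum\lambda(n)n^{-z}$ now converges for $\Re z>0$. Its exponential is $F(z)$, by analytic continuation. As $\delta\to0^+$,
\[
\sum_n\lambda(n)n^{-\delta-it_0}=\delta\int_0^\infty M(u)e^{-\delta u}du=r\log\delta+r\gamma_0+c_0+o(1).
\]
Since $r\leq1$, this gives $e^{c_0}=e^{-r\gamma_0}L^{(r)}(s)$.

Finally, $-\sum_{p\leq x}\log L_p(p^{-s})$ differs from $M(\log x)$ only by the terms $n=p^m>x$ with $p\leq x$. The series $\sum_p\sum_{m\geq2}|\lambda(p^m)|$ converges, by the bound for $R_2$ in the proof of Lemma \ref{R lem}. So these terms tend to zero. Taking exponentials gives (\ref{drh}), and Theorem \ref{drh thm} is proved.

\end{document}
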